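\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\def\NN{{\mathbb N}}
\def\RR{{\mathbb R}}
\def\QQ{{\mathbb Q}}
\def\PP{{\mathbb P}}
\def\EE{{\mathbb E}}
\def\one{{\mathbf 1}}
\def\Ga{\Gamma}
\def\Lk{{\rm Lk}}

\begin{document}

\title{Nonamenable groups with and without Liouville models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Ga$ be a cocompact lattice in a semisimple algebraic group of positive
rank over a non-archimedean local field. We show that $\Ga$ is quasi-isometric
to a graph of bounded degree without non-constant positive harmonic functions
if and only if the rank is at least two. We also show that every direct product
of two nonamenable finitely generated groups is quasi-isometric to a graph of
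bounded degree without non-constant bounded harmonic functions. Each of these
results disproves the conjecture of Benjamini and Kozma that a graph
quasi-isometric to a nonamenable Cayley graph is never Liouville. The simplest
counterexample is quasi-isometric to $F_2\times F_2$.
\end{abstract}

\section{Introduction}
\label{S1}

Let $X$ be a graph. Our graphs are simple, connected and of bounded degree, and
we use the same letter for a graph and its vertex set. A real function on $X$
is \emph{harmonic} if its value at each vertex is the mean of its values at the
neighbours. The graph is \emph{Liouville} if all bounded harmonic functions are
constant, and \emph{strongly Liouville} if all positive harmonic functions are
constant. The second property implies the first. The graph is
\emph{nonamenable} if $\inf|\partial S|/|S|>0$, where $S$ runs over the
non-empty finite sets of vertices.

By a classical theorem of Furstenberg, a Cayley graph of a nonamenable group is
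never Liouville (see \cite{KV}). Nonamenability is invariant under
quasi-isometries of graphs, while the Liouville property is not
(\cite{Lyons}, \cite{Benjamini}). Nonamenability alone does not produce bounded
harmonic functions: Benjamini and Kozma \cite{BK} obtained a nonamenable
Liouville graph by placing expanders on the levels of a binary tree (for
manifolds, see \cite{BC}). They conjectured that the large scale geometry of a
nonamenable \emph{group} does suffice.

\medskip
\noindent
\textbf{Conjecture} (\cite[Section 3]{BK}). \emph{A graph quasi-isometric to a
nonamenable Cayley graph is not Liouville.}
\medskip

By a \emph{Liouville model} of a metric space, or of a finitely generated
group, we mean a Liouville graph quasi-isometric to it. We call a Euclidean
building, possibly reducible, \emph{strongly transitive} if its type-preserving
automorphisms act transitively on the pairs formed by an apartment of the
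complete system and a chamber in it. We prove the following two theorems.

\begin{theorem}
\label{Theo1}
Every thick, locally finite, strongly transitive Euclidean building of
dimension at least two is quasi-isometric to a strongly Liouville graph.
\end{theorem}

\begin{theorem}
\label{Theo2}
Let $X_1$ and $X_2$ be nonamenable graphs. Then $X_1\times X_2$ has a Liouville
model. In particular, so does the direct product of any two nonamenable
finitely generated groups.
\end{theorem}

Thus the conjecture is false. Both theorems apply to the product of two
$4$-regular trees, which is a Cayley graph of $F_2\times F_2$.
Theorem~\ref{Theo1} leads to a dichotomy for lattices.

\begin{corollary}
\label{CorRank}
Let $\mathbf G$ be a semisimple algebraic group over a non-archimedean local
field $\mathbf k$, of $\mathbf k$-rank $r\geq1$, and let $\Ga$ be a cocompact
lattice in $\mathbf G(\mathbf k)$. If $r\geq2$, then $\Ga$ is quasi-isometric
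to a strongly Liouville graph. If $r=1$, then $\Ga$ has no Liouville model.
\end{corollary}

Such lattices exist whenever $\mathbf k$ has characteristic zero \cite{BH}.
Taking $SL_3(\QQ_p)$, we see that the conjecture fails even for groups with
Kazhdan's Property (T). Theorem~\ref{Theo2} covers the cocompact lattices in
semisimple real Lie groups with finite centre and at least two non-compact
simple factors. We do not decide the case of simple real Lie groups of higher
rank.

The conjecture holds for hyperbolic groups, by Ancona's work on nonamenable
hyperbolic graphs \cite{Ancona}, and we know of no earlier counterexample.
Theorem~\ref{Theo2} needs a hypothesis on both factors: by
Proposition~\ref{PropTree} below, $F_2\times\Ga$ has no Liouville model when
$\Ga$ has subexponential growth.

Our method resembles, and takes its language from, the work of Bekka and Lubotzky \cite{BL} on the spectral
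gap of tree lattices. They transfer an analytic question to a weighted quotient
graph, called a diagram, where it is decided by the geometric variation of the
measure along rays. They obtain a counterexample by prescribing the weights on
longer and longer stretches of a ray and then lifting the diagram. We argue similarly
for the quotient of a building by a vertex stabilizer. The diagram is then a
Weyl chamber with an exponentially growing measure. We prescribe weights which
drain it into a single ray, and we let this ray follow each edge of the chamber
in turn, for longer and longer stretches. The lifted random walk escapes to
infinity but forgets its direction. In a product of two trees, for instance,
each coordinate returns to the root infinitely often, while the other one is
far away.

The idea of redirecting a random walk by a bounded change of weights goes back
to \cite{Lyons} and \cite{Benjamini}. The drift that we use, in which the
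branching of one coordinate pushes another one backwards, is familiar from
Diestel--Leader graphs \cite{Bertacchi}.

Section~\ref{S2} contains the construction on diagrams and ends with a
criterion for the existence of a strongly Liouville model
(Proposition~\ref{PropCriterion}). Theorems~\ref{Theo1} and \ref{Theo2} are
proved in Sections~\ref{S3} and \ref{S4}, and Corollary~\ref{CorRank} in
Section~\ref{S5}.

\section{Harmonic functions and diagrams}
\label{S2}

It is convenient to work with weights. An \emph{admissible conductance} on a
graph $X$ is a symmetric function $c:X\times X\to\QQ_{\geq0}$ which takes
finitely many values, is positive on pairs of adjacent vertices, and vanishes
on pairs at sufficiently large distance. Put $c(x)=\sum_yc(x,y)$. The random
walk of $c$ moves from $x$ to $y$ with probability $c(x,y)/c(x)$. A function
$u$ is \emph{$c$-harmonic} if $\sum_yc(x,y)(u(y)-u(x))=0$ for all $x$.

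\begin{lemma}
\label{LemGraph}
Let $c$ be an admissible conductance on $X$. If all bounded (respectively,
positive) $c$-harmonic functions are constant, then $X$ is quasi-isometric to a
Liouville (respectively, strongly Liouville) graph.
\end{lemma}

\begin{proof}
After scaling, $c$ takes integer values. Define a graph $Y$ by starting from
the vertices of $X$, without edges, and adding for each unordered pair $x\neq
y$ exactly $c(x,y)$ new vertices adjacent to $x$ and $y$. Then $Y$ is simple,
connected and of bounded degree, and the inclusion $X\to Y$ is a
quasi-isometry. A harmonic function $u$ on $Y$ takes the value $(u(x)+u(y))/2$
at the new vertices between $x$ and $y$. So $u$ is determined by its
restriction to $X$, and this restriction is $c$-harmonic.
\end{proof}

Let $K$ be a profinite group acting on $X$ by automorphisms, with open vertex
stabilizers $K_x$. Let $c$ be a $K$-invariant admissible conductance. For
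orbits $S,S'$ and $x\in S$, put
$$
\mu(S)=|S|=\frac1{{\rm vol}(K_x)},\qquad i(S,S')=\sum_{y\in S'}c(x,y).
$$
Then $\mu(S)\,i(S,S')=\mu(S')\,i(S',S)$. So $K\backslash X$ is a diagram as in
\cite[Section 2]{BL}, except that its volume may be infinite. The image of the
random walk in $K\backslash X$ is a Markov chain, with transition probabilities
proportional to $i$. The harmonic functions of this chain are the $K$-invariant
$c$-harmonic functions.

We consider actions whose orbits $S_n$ are indexed by $n\in\NN^r$, where
$\NN=\{0,1,\dots\}$. Let $e_1,\dots,e_r$ be the standard basis of $\RR^r$. We
say that a vertex \emph{lies over the $i$-th axis} if it belongs to $S_{me_i}$
for some $m\in\NN$. In the following conditions, $C_0\geq1$ and
$a_1,\dots,a_r>0$ are constants, and $\|v\|=\sum_ia_i|v_i|$ for $v\in\RR^r$.

\begin{itemize}
\item[(D1)] There is an edge between $S_n$ and $S_{n+e_i}$, for all $n$ and
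$i$. If there is an edge between $S_n$ and $S_{n'}$, then $\|n-n'\|\leq C_0$.
\item[(D2)] $C_0^{-1}e^{\|n\|}\leq|S_n|\leq C_0e^{\|n\|}$ for all $n$.
\item[(D3)] If $y_i$ lies over the $i$-th axis for $i=1,\dots,r$, then the
stabilizers $K_{y_1},\dots,K_{y_r}$ generate $K$.
\end{itemize}

\begin{proposition}
\label{PropDiagram}
Assume {\rm (D1)} and {\rm (D2)}. There is a $K$-invariant admissible
conductance $c$ on $X$ with the following properties:
\begin{itemize}
\item[(i)] for each $i$ and each starting point, the random walk of $c$ almost
surely lies over the $i$-th axis at infinitely many times;
\item[(ii)] every $K$-invariant non-negative $c$-harmonic function is constant.
\end{itemize}
\end{proposition}

\begin{proof}
The construction depends on an integer $A$. All the estimates below hold once
$A$ is large enough in terms of $C_0$, the $a_i$ and the maximal degree $d$ of
$X$. Put $a=\sum_ia_i$. The norm $\|\cdot\|$ is linear on the cone
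$\RR_{\geq0}^r$, and taking integer parts of the coordinates,
$v\mapsto\lfloor v\rfloor$, moves a point by at most $a$.

\medskip
\noindent
$\bullet$ \emph{First step: a ray, and a map which drains the diagram into it.}
Define a continuous map $\beta:[0,\infty)\to\RR_{\geq0}^r$ as follows. For
$k\in\NN$, it equals $e_i/a_i$ on $[4^k,2\cdot4^k]$, where $i\equiv k$ modulo
$r$, and it is affine on $[2\cdot4^k,4^{k+1}]$. On $[0,1]$ it is constant. The
curve $\gamma(s)=s\beta(s)$ is $5$-Lipschitz, and $\|\gamma(s)\|=s$. The
function
$$
\delta(v)=\big\|v-\gamma(\|v\|)\big\|,\qquad v\in\RR_{\geq0}^r,
$$
is $6$-Lipschitz, and $\delta(v)\leq2\|v\|$. Put
$$
z_j=\lfloor\gamma(jA)\rfloor,\qquad Z=\{z_j:j\in\NN\}.
$$
Then $jA-a\leq\|z_j\|\leq jA$ and $\delta(z_j)\leq6a$. Each coordinate axis
contains infinitely many of the $z_j$.

We define $\Phi:\NN^r\to\NN^r$. If $\delta(n)\leq2A^2$, let $\Phi(n)=z_j$,
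where $j$ is the least integer with $jA\geq\|n\|+A/2$. Otherwise, let $p$ be
the point at distance $A^2$ from $n$ on the segment from $n$ to
$\gamma(\|n\|)$, and let $\Phi(n)=\lfloor p+Ae_1/a_1\rfloor$. In this second
case $\|p\|=\|n\|$ and $\delta(p)=\delta(n)-A^2$, so that
$\delta(\Phi(n))\leq\delta(n)-A^2+6(A+a)$. We obtain $\Phi(z_j)=z_{j+1}$ and,
for all $n$,
\begin{equation}
\label{EqStep}
A/3\leq\|\Phi(n)\|-\|n\|\leq2A,\qquad\|\Phi(n)-n\|\leq3A^2,
\end{equation}
\begin{equation}
\label{EqDrain}
\Phi(n)\in Z\qquad\text{or}\qquad\delta(\Phi(n))\leq\delta(n)-A^2/2.
\end{equation}

\medskip
\noindent
$\bullet$ \emph{Second step: the conductance.}
Let $R=\lceil3A^2/\min_ia_i\rceil$. For $x\in S_n$, let $N(x)$ be the set of
vertices of $S_{\Phi(n)}$ at distance at most $R$ from $x$. This set is
non-empty: $n$ and $\Phi(n)$ are joined in $\NN^r$ by at most $R$ steps
$\pm e_i$, and by (D1) this path lifts to a path starting at $x$. Put
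$f(x,y)=1/|N(x)|$ if $y\in N(x)$, and $f(x,y)=0$ otherwise. Then
$$
c(x,y)=f(x,y)+f(y,x)+A^{-1}\one_{\{x\sim y\}}
$$
is a $K$-invariant admissible conductance.

Let $x\in S_n$. We have $\sum_yf(x,y)=1$. If $\Phi(m)=n$, then $\sum_{y\in
S_m}f(y,x)$ does not depend on $x\in S_n$, and therefore equals $|S_m|/|S_n|$.
By (D2) and (\ref{EqStep}), this ratio lies between $C_0^{-2}e^{-2A}$ and
$C_0^2e^{-A/3}$. There are at most $(2R+1)^r$ such points $m$, a number
polynomial in $A$. Hence
$$
1\leq c(x)\leq1+\eta,\qquad\text{where }\eta=(d+1)/A.
$$
Let $(W_t)$ be the image of the random walk in $\NN^r$. It has the following
properties.
\begin{itemize}
\item[(a)] From $n$, it moves to $\Phi(n)$ with probability at least $1-\eta$.
We call every other step \emph{bad}.
\item[(b)] From $\Phi(n)$, it moves to $n$ with probability at least $e^{-3A}$.
\item[(c)] Every step changes $\|W_t\|$ by at most $2A$, and $\delta(W_t)$ by
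at most $18A^2$.
\end{itemize}

\medskip
\noindent
$\bullet$ \emph{Third step: returns to the ray.}
Let $T=\min\{t\geq1:W_t\in Z\}$. If $T>t$ and exactly $b$ of the first $t$
steps are bad, then (\ref{EqDrain}) and (c) give
$$
0\leq\delta(W_t)\leq\delta(W_0)-(t-b)A^2/2+18A^2b.
$$
For $t\geq4\delta(W_0)/A^2$, this forces $b\geq t/74$. Put
$\theta=2\eta^{1/74}$, so that $\theta\to0$ as $A\to\infty$. By (a) and a union
bound over the positions of the bad steps,
\begin{equation}
\label{EqReturn}
\PP_n(T>t)\leq\theta^t\qquad\text{for all integers }t\geq4\delta(n)/A^2.
\end{equation}
When $n\in Z$, this holds for all $t\geq1$.

So the chain visits $Z$ infinitely often. Write $z_{J_0},z_{J_1},\dots$ for the
successive visits; $(J_k)$ is a Markov chain on $\NN$. Start at any $z_j$ and
put $\xi=J_1-J_0$. Then $\PP(\xi\neq1)\leq\eta\leq\theta$ by (a), and
$|\xi|\leq2T$ by (c). With (\ref{EqReturn}), this gives
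$$
\PP(\xi=s)\leq\theta_s:=\theta^{\max(1,|s|/4)}
\qquad\text{for every integer }s\neq1.
$$
We take $A$ so large that $\sum_s2^{|s|}\theta_s\leq1/8$ and $\theta<e^{-24}$.
Then $\EE(2^{-\xi})\leq3/4$, and so
$$
\EE\big(2^{J_0-J_k}\big)\leq(3/4)^k.
$$
It follows that $J_k\to\infty$ almost surely, and that the expected number of
visits of $(J_k)$ to any given state is at most $4$.

Let $l\leq j$. If $(J_k)$ starts at $l$ and misses $j$, it jumps over $j$. A
jump of length $s\geq2$ over $j$ starts from one of $s-1$ states. So the
expected number of jumps over $j$ is at most $4\sum_{s\geq2}(s-1)\theta_s\leq
1/2$. Thus
\begin{equation}
\label{EqHit}
\PP_{z_l}(W_t=z_j\text{ for some }t)\geq1/2\qquad\text{for all }j\geq l.
\end{equation}
In particular, from any state, $(W_t)$ visits the $i$-th axis at a later time
with probability at least $1/2$. L\'evy's zero-one law now gives (i).

\medskip
\noindent
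$\bullet$ \emph{Fourth step: harmonic functions on the diagram.}
Let $u\geq0$ be harmonic for $(W_t)$. Subtracting a constant, we may assume
that $\inf u=0$. By (\ref{EqHit}) and optional stopping,
\begin{equation}
\label{EqHarnack}
u(z_j)\leq2u(z_l)\qquad\text{for all }j\geq l.
\end{equation}
So $M=\sup_Zu$ is finite. By (b), $u(n)\leq e^{3A}u(\Phi(n))$. By
(\ref{EqDrain}), $\Phi^k(n)\in Z$ for some $k\leq1+2\delta(n)/A^2\leq
1+4\|n\|/A^2$. Hence
$$
u(n)\leq M\exp\big(3A+12\|n\|/A\big).
$$
By (c), we get $u(W_t)\leq M'e^{24t}$, where $M'$ depends on the starting point
but not on $t$. Since $\theta<e^{-24}$, (\ref{EqReturn}) shows that
$\EE_n\big(u(W_t)\one_{\{T>t\}}\big)\to0$. Letting $t\to\infty$ in
$u(n)=\EE_n u(W_{\min(t,T)})$, we obtain
\begin{equation}
\label{EqMean}
u(n)=\EE_n\,u(W_T)\qquad\text{for all }n\in\NN^r.
\end{equation}
Therefore $\inf_Zu=0$, and (\ref{EqHarnack}) implies that $u(z_j)\to0$.
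Iterating (\ref{EqMean}) gives $u(n)=\EE_n\,u(z_{J_k})$ for all $k$. As
$J_k\to\infty$, dominated convergence shows that $u=0$. This proves (ii).
\end{proof}

Condition (D3) allows us to pass from the diagram back to the graph.

\begin{proposition}
\label{PropCriterion}
Assume {\rm (D1)}, {\rm (D2)} and {\rm (D3)}. Then $X$ is quasi-isometric to a
strongly Liouville graph.
\end{proposition}

\begin{proof}
Let $c$ be given by Proposition~\ref{PropDiagram}, and let $u\geq0$ be
$c$-harmonic. By Lemma~\ref{LemGraph}, it suffices to show that $u$ is
constant.

For an open normal subgroup $N$ of $K$, put $u_N(x)=\int_Nu(kx)\,dk$, with the
Haar probability measure of $N$. This function is $c$-harmonic, and
$u_N\leq[K:N]\,u_K$. By (ii), $u_K$ is constant. Hence $u_N$ is bounded.

For $x\in X$, define a function $U_x$ on the finite group $K/N$ by
$U_x(k)=u_N(kx)$. It is invariant under right translation by $K_xN/N$. Let
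$(Y_t)$ be the random walk of $c$, started at $x$. For each $k$, the sequence
$U_{Y_t}(k)$ is a bounded martingale. So $U_{Y_t}$ converges almost surely to a
random function $U_\infty$ on $K/N$, and $U_x=\EE\,U_\infty$.

The group $K/N$ has finitely many subgroups. So by (i), almost surely there is
for each $i$ a vertex $y_i$ over the $i$-th axis such that $K_{Y_t}N=K_{y_i}N$
for infinitely many $t$. Then $U_\infty$ is right invariant under all the
$K_{y_i}$, and is constant on $K/N$ by (D3). Hence $U_x$ is constant on $K/N$.
This means that $u_N$ is $K$-invariant, so it is constant by (ii). Finally, $u$
agrees with $u_N$ at any two given vertices when $N$ is small enough.
\end{proof}

\section{Proof of Theorem~\ref{Theo1}}
\label{S3}

We begin with the case which already disproves the conjecture. Let $X$ be the
product of two $(q+1)$-regular trees, with $q\geq2$. Let $K=K_1\times K_2$,
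where $K_i$ is the stabilizer of a root in the automorphism group of the $i$-th
tree. The orbits are the products $S_{(n_1,n_2)}$ of spheres around the roots.
Conditions (D1) and (D2) hold with $a_1=a_2=\log q$. A vertex over the first
axis is fixed by $K_2$, and a vertex over the second axis is fixed by $K_1$.
This gives (D3), and Proposition~\ref{PropCriterion} applies.

Now let $\Delta$ be any building as in the theorem, of dimension $r\geq2$. We
refer to \cite{AB} for buildings. Let $o$ be a special vertex, and let $K$ be
its stabilizer in the group of type-preserving automorphisms. This is a
profinite group. By a \emph{sector} we always mean a closed sector with tip
$o$. Fix an apartment containing $o$, viewed as a vector space with origin $o$,
and a sector $\mathcal C$ in it. By strong transitivity, $K$ is transitive on
the sectors, and each $K$-orbit in $\Delta$ meets $\mathcal C$ in exactly one
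point. The resulting map $\Delta\to\mathcal C$ is isometric on each chamber,
hence $1$-Lipschitz.

Choose non-zero vectors $v_1,\dots,v_r$ on the $r$ extreme rays of $\mathcal
C$, such that the translations by the $v_i$ belong to the affine Weyl group.
Put
$$
S_n=K\cdot(n_1v_1+\dots+n_rv_r),\qquad X=\bigcup_{n\in\NN^r}S_n.
$$
Every point of $\Delta$ is within some fixed distance $\rho$ of $X$. Join two
distinct points of $X$ when their distance is at most $2\rho+1+\max_i|v_i|$.
This makes $X$ a connected graph of bounded degree, quasi-isometric to
$\Delta$, on which $K$ acts. It satisfies (D1), because the map
$\Delta\to\mathcal C$ is Lipschitz. By Proposition~\ref{PropCriterion}, it
remains to check (D2) and (D3).

\medskip
\noindent
$\bullet$ \emph{Condition} (D2).
Let $I\leq K$ be the stabilizer of the chamber of $\mathcal C$ containing $o$.
For $w$ in the affine Weyl group, the chambers at Weyl distance $w$ from this
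chamber form one $I$-orbit; let $q_w$ be their number. We have
$q_{ww'}=q_wq_{w'}$ when the lengths of $w$ and $w'$ add, and lengths do add
for translations by vectors of $\mathcal C$. So the translation by $\sum
n_iv_i$ has $q_w=\prod_iq_{v_i}^{n_i}$, and $q_{v_i}\geq2$ by thickness. The
index $[K:I]$ is finite, and each vertex lies in a bounded number of chambers.
Hence $|S_n|$ is within a constant factor of $q_w$. This is (D2), with
$a_i=\log q_{v_i}$.

\medskip
\noindent
$\bullet$ \emph{Condition} (D3).
The link $\Lk$ of $o$ is a thick spherical building of rank $r$, on which $K$
acts strongly transitively. By the theory of Tits systems, a proper subgroup of
$K$ which contains the stabilizer of a chamber of $\Lk$ fixes a vertex of
$\Lk$, and the stabilizer of a chamber fixes no vertex outside that chamber.

A sector $\omega$ has a germ $\bar\omega$, which is a chamber of $\Lk$. Its
stabilizer $K_\omega$ fixes $\omega$ pointwise. A type-preserving isomorphism
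between two apartments which fixes a common chamber fixes their intersection.
So, by strong transitivity, $K_\omega$ is transitive on the apartments
containing $\omega$. We use two standard facts (see \cite[Section
1]{Parreau}): a sector and a chamber containing $o$ lie in a common apartment,
and so do two sectors with opposite germs. They have the following
consequences.
\begin{itemize}
\item[($\alpha$)] $K_\omega$ is transitive on the chambers of $\Lk$ at any
given Weyl distance from $\bar\omega$. So it has the same orbits in $\Lk$ as
the stabilizer of $\bar\omega$.
\item[($\beta$)] $K_\omega$ is transitive on the sectors whose germ is opposite
to $\bar\omega$.
\end{itemize}

Let $y_i$ lie over the $i$-th axis, and let $H$ be the subgroup generated by
$K_{y_1},\dots,K_{y_r}$. Each $y_i$ lies on the $i$-th extreme ray of some
sector $\omega_i$. Note that $H$ contains $K_\omega$ for every sector $\omega$
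containing one of the $y_i$.

We claim that $H$ is transitive on the chambers of $\Lk$. The setwise
stabilizer in $K$ of the orbit $H\bar\omega_1$ contains $H$, and by ($\alpha$)
it contains the stabilizer of $\bar\omega_1$. If the claim fails, this setwise
stabilizer is a proper subgroup, so $H$ fixes a vertex $p$ of $\Lk$, of type
$i$ say. Since $r\geq2$, we can choose $j\neq i$. By ($\alpha$), $p$ belongs to
the germ of every sector containing $y_j$. In an apartment containing
$\omega_j$, reflect $\omega_j$ in the wall spanned by its extreme rays other
than the $i$-th one. The reflected sector still contains $y_j$, but its germ
and $\bar\omega_j$ have different vertices of type $i$. This contradiction
proves the claim.

By the claim, the orbit $H\omega_1$ contains a sector with germ opposite to
$\bar\omega_1$. By ($\beta$), it contains all sectors with this germ. By the
claim again, it contains all sectors. Since $K_{\omega_1}\leq H$, we conclude
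that $H=K$. So (D3) holds, and Theorem~\ref{Theo1} follows. \qed

\section{Proof of Theorem~\ref{Theo2}}
\label{S4}

There is now no group to divide by. We will define two conductances on
$X=X_1\times X_2$. For each of them, one coordinate of the random walk is by
itself a Markov chain, after a time change, and the other coordinate is pushed
towards a root. The first property replaces the passage to the diagram: no
information flows from the coordinate being erased to the other one. We then
alternate between the two conductances on larger and larger regions.

Fix roots $o_i\in X_i$, write $|x|=d(o_i,x)$ for $x\in X_i$, and let $d$ bound
the degrees of $X_1$ and $X_2$. By nonamenability, there is an integer $b\geq1$
such that the $b$-neighbourhood of every finite set $S\subset X_i$ has at least
$16|S|$ elements. The marriage theorem of Hall and Rado (see \cite{CGH}) then
gives maps $\psi_i:X_i\to X_i$ which move points by at most $b$ and all of
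whose fibres have exactly $16$ elements.

Let $\pi_i:X_i\to X_i$ move each $x$ by $\min(|x|,4b)$ steps along a geodesic
towards $o_i$. For $x,y\in X_i$, put
\begin{align*}
k_i(x,y)&=\one_{\{y=\pi_ix\}}+\one_{\{y=\psi_ix\}}
+\big(|\pi_i^{-1}(x)|+12\big)\one_{\{y=x\}},\\
w_i(x)&=|\pi_i^{-1}(x)|+14.
\end{align*}
The function $w_i$ is bounded, and the diagonal term of $k_i$ is chosen so that
\begin{equation}
\label{EqSums}
\sum_yk_i(x,y)=w_i(x),\qquad\sum_yk_i(y,x)=2w_i(x).
\end{equation}

Let $N$ be a large integer and $Q=16^N$. For $x=(x_1,x_2)$ and $y=(y_1,y_2)$ in
$X$, put
\begin{align*}
f_1(x,y)&=\one_{\{\psi_1^Ny_1=x_1\}}\,k_2(x_2,y_2),\\
f_2(x,y)&=k_1(x_1,y_1)\,\one_{\{\psi_2^Ny_2=x_2\}},\\
c_0(x,y)&=w_2(x_2)\one_{\{x_1\sim y_1,\ x_2=y_2\}}
+w_1(x_1)\one_{\{x_1=y_1,\ x_2\sim y_2\}}.
\end{align*}
Every function $\tau:X\to\{1,2\}$ defines an admissible conductance
$$
c_\tau(x,y)=f_{\tau(x)}(x,y)+f_{\tau(y)}(y,x)+c_0(x,y),
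$$
which vanishes at distances greater than $R=(N+4)b$. Let $P_\tau$ be the
transition operator of its random walk. Until $N$ is fixed, $C$ denotes
constants independent of $N$ and $\tau$. By (\ref{EqSums}), we have $Q\leq
c_\tau(x)\leq CQ$.

\medskip
\noindent
$\bullet$ \emph{First step: one coordinate is pushed towards its root.}
Put $V_i(x)=(3/2)^{|x|/b}$ for $x\in X_i$. Then $V_i(\psi_ix)\leq\frac32V_i(x)$
and $V_i(\pi_ix)\leq\frac14V_i(x)+1$. If $\tau=1$ on the ball of radius $R$
around $x\in X$, it follows that
\begin{equation}
\label{EqDrift}
\begin{split}
\sum_yc_\tau(x,y)\big(V_2(y_2)-V_2(x_2)\big)
&\leq Q\big(1-\tfrac14V_2(x_2)\big)+CV_2(x_2)\\
&\leq Q\big(1-\tfrac18V_2(x_2)\big)
\end{split}
\end{equation}
for large $N$. The same holds with the indices $1$ and $2$ exchanged.

\medskip
\noindent
$\bullet$ \emph{Second step: a height function.}
On $\ell^2(X_i)$, consider the adjacency operator ${\rm Adj}_i$ and the
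operators
$$
M_i\varphi(x)=\frac1{16}\sum_{y\in\psi_i^{-1}(x)}\varphi(y),\qquad
M_i^*\varphi(x)=\frac1{16}\varphi(\psi_ix),
$$
which have norm $1/4$. The operator $B_i=\frac32(M_i+M_i^*)+\frac1{5d}{\rm
Adj}_i$ has norm less than $1$. So $F_i=\sum_{n\geq0}B_i^n\one_{\{o_i\}}$ is a
strictly positive function in $\ell^2(X_i)$, and $B_iF_i\leq F_i$. Hence
\begin{equation}
\label{EqF}
M_iF_i\leq\tfrac23F_i,\qquad M_i^*F_i\leq\tfrac23F_i,\qquad
F_i(y)\leq5d\,F_i(x)\ \text{ for }x\sim y.
\end{equation}
Put $F(x)=F_1(x_1)F_2(x_2)$. By (\ref{EqSums}) and (\ref{EqF}),
\begin{align*}
\sum_y\big(f_1(x,y)+f_1(y,x)\big)F(y)
&\leq CQ\,\big(M_1^NF_1+(M_1^*)^NF_1\big)(x_1)\,F_2(x_2)\\
&\leq2CQ\,(2/3)^NF(x).
\end{align*}
The same bound holds for $f_2$, and $\sum_yc_0(x,y)F(y)\leq CF(x)$. We now fix
$N$ so large that (\ref{EqDrift}) holds and that $P_\tau F\leq F/2$ for every
$\tau$.

Put $h=-\log F$. The sets $\{h\leq L\}$ are finite, because $F\in\ell^2(X)$.
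By (\ref{EqF}), $h$ is Lipschitz; choose $\Lambda$ such that
$|h(x)-h(y)|\leq\Lambda$ whenever $d(x,y)\leq R$. Let $(Y_t)$ be the random
walk of any $c_\tau$. Since $2^tF(Y_t)$ is a supermartingale, we have
$\PP_x\big(h(Y_t)\leq h(x)+1\big)\leq e\,2^{-t}$. This bound and the maximal
inequality for $F(Y_t)$ give, for all $x$ and $L$,
\begin{equation}
\label{EqSlab}
\EE_x\,\big|\{t:L-1<h(Y_t)\leq L\}\big|\leq6,
\end{equation}
\begin{equation}
\label{EqBack}
\PP_x\big(h(Y_t)\leq h(x)-3\text{ for some }t\big)\leq e^{-3}.
\end{equation}

We will choose numbers $L_0<L_1<\cdots$ tending to infinity, with $L_0<\min h$.
On the region $\{L_{m-1}<h\leq L_m\}$, we set $\tau=1$ for odd $m$ and $\tau=2$
for even $m$.

\medskip
\noindent
$\bullet$ \emph{Third step: erasing the second coordinate.}
We show that there are constants $p>0$ and $C_1$ with the following property.
Let $m$ be odd and let $L_0,\dots,L_{m-1}$ be given. If $L_m$ is large enough,
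then, whatever the later choices, the walk started at any point within distance
$m$ of $(o_1,o_2)$ hits the finite set
$$
E_m=\{y\in X:\ y_2=o_2,\ \ L_m+\Lambda+3\leq h(y)\leq L_m+C_1\}
$$
with probability at least $p$.

Put $L=L_m-\Lambda$, and let $\sigma$ be the first time at which $h(Y_t)>L$. It
is almost surely finite. If $L_{m-1}+\Lambda<h(x)\leq L$, then (\ref{EqDrift})
applies at $x$. Viewing $V_2$ as a function on $X$, we get $P_\tau
V_2(x)\leq(1-\kappa)V_2(x)+1$ for a constant $\kappa\in(0,1)$. Choose $s>0$
with $(1-\kappa)e^{s\Lambda}\leq1$, and put $G(x)=V_2(x_2)e^{s(h(x)-L)}$. At
the same points $x$,
$$
P_\tau G(x)\leq G(x)+e^{s\Lambda}e^{s(h(x)-L)}.
$$
On the finite set $\{h\leq L_{m-1}+\Lambda\}$ we have $P_\tau G=O(e^{-sL})$ as
$L\to\infty$, and also $G(Y_0)=O(e^{-sL})$. Sum these inequalities along the
walk up to time $\sigma$. By (\ref{EqSlab}) and Fatou's lemma,
$$
\EE\,V_2(Y_\sigma)\leq\EE\,G(Y_\sigma)
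\leq\frac{6e^{s\Lambda}}{1-e^{-s}}+O(e^{-sL}).
$$
So there is $C_2$, independent of $m$, such that for large $L_m$ the second
coordinate of $Y_\sigma$ is within distance $C_2$ of $o_2$ with probability at
least $1/2$. Moreover $L<h(Y_\sigma)\leq L_m$.

From such a point, move the second coordinate to $o_2$; this changes $h$ by a
bounded amount. By (\ref{EqF}), every $y_1\in X_1$ has a $\psi_1$-preimage at
which $F_1$ is at most $\frac23F_1(y_1)$. Passing to such a preimage a bounded
number of times, we raise $h$ to at least $L_m+\Lambda+3$. We have described a
path in $X$ whose length is bounded independently of $m$, and which ends in
$E_m$ for a suitable constant $C_1$. Each edge of $X$ has transition
probability at least $1/(CQ)$. This gives the required $p$.

\medskip
\noindent
$\bullet$ \emph{Fourth step: erasing the first coordinate.}
Let $m$ be odd and let $L_0,\dots,L_m$ be given. We show that, if $L_{m+1}$ is
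large enough, then, whatever the later choices, every $c_\tau$-harmonic
function $u:X\to[0,1]$ satisfies
\begin{equation}
\label{EqOsc}
|u(y)-u(y')|\leq1/2\qquad\text{for all }y,y'\in E_m.
\end{equation}

Let $c'$ be the conductance defined by the constant function $2$. Consider the
continuous time chain which jumps from $x$ to $y$ at rate $c'(x,y)/w_1(x_1)$.
By (\ref{EqSums}), its jumps from $x$ are the following.
\begin{itemize}
\item[(1)] The second coordinate jumps to each point of $\psi_2^{-N}(x_2)$ at
rate $1$. At the same time, the first one moves with law
$k_1(x_1,\cdot)/w_1(x_1)$.
\item[(2)] The second coordinate jumps to $\psi_2^Nx_2$ at rate $2$. At the
same time, the first one moves with law $k_1(\cdot,x_1)/(2w_1(x_1))$.
\item[(3)] The second coordinate alone jumps to each neighbour at rate $1$.
\item[(4)] The first coordinate alone jumps to each neighbour at rate
$w_2(x_2)/w_1(x_1)$.
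\end{itemize}
The rates in (1), (2) and (3) do not depend on $x_1$. Two points $y,y'\in E_m$
have the same second coordinate. So we can couple the chains $(Y_t)$ and
$(Y'_t)$ started at $y$ and $y'$ by letting them make the jumps (1), (2), (3)
simultaneously, with the same second coordinate, all other choices being
independent.

The two chains meet almost surely. Indeed, (\ref{EqDrift}) shows that
$\EE\big(V_1(Y_t)+V_1(Y'_t)\big)$ is bounded in $t$. By Fatou's lemma, there is
almost surely an integer $\rho$ such that both first coordinates are within
distance $\rho$ of $o_1$ at infinitely many integer times. All rates are
bounded above, and those in (4) are bounded below. So, from such a position,
both first coordinates equal $o_1$ one unit of time later with a probability
bounded below in terms of $\rho$. The conditional Borel--Cantelli lemma,
applied for each $\rho$, shows that this eventually happens.

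Stop both chains when they meet, or when one of them leaves the region
$$
\{L_m+\Lambda<h\leq L_{m+1}-\Lambda\}.
$$
By (\ref{EqBack}), the probability of leaving it from below is at most
$2e^{-3}<1/4$. Since $E_m$ is finite and the chains meet almost surely, we can
choose $L_{m+1}$ so that, for all $y,y'\in E_m$, the probability of leaving it
from above before meeting is at most $1/4$. At the points $x$ of this region,
$c_\tau(x,\cdot)=c'(x,\cdot)$. So the stopped process $u(Y_t)-u(Y'_t)$ is a
martingale with values in $[-1,1]$, whose final value is $0$ with probability
at least $1/2$. This proves (\ref{EqOsc}).

\medskip
\noindent
$\bullet$ \emph{Conclusion.}
Choose the $L_m$ inductively by the last two steps, with $L_m\geq L_{m-1}+1$.
Suppose that there is a non-constant bounded $c_\tau$-harmonic function $u$,
and normalize it so that $\inf u=0$ and $\sup u=1$. Let $x,x'\in X$, and take
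an odd $m$ such that both are within distance $m$ of $(o_1,o_2)$. By the third
step and optional stopping,
$$
u(x)\geq p\min_{E_m}u,\qquad1-u(x')\geq p\big(1-\max_{E_m}u\big).
$$
By (\ref{EqOsc}), it follows that $u(x)+1-u(x')\geq p/2$ for all $x,x'$. This
contradicts the normalization. Theorem~\ref{Theo2} now follows from
Lemma~\ref{LemGraph}. \qed

\section{Proof of Corollary~\ref{CorRank}}
\label{S5}

The obstruction in rank one is a standard consequence of the spectral gap of a
nonamenable graph. We give it in a form which also covers $F_2\times\mathbb Z$.

\begin{proposition}
\label{PropTree}
Let $\mathcal T$ be a tree of bounded degree with all degrees at least $3$, and
let $X'$ be a graph of subexponential growth. Then $\mathcal T\times X'$ has no
Liouville model.
\end{proposition}

\begin{proof}
Let $Y$ be a graph quasi-isometric to $\mathcal T\times X'$, and let $(Y_t)$ be
its simple random walk from a vertex $y_0$. Since $Y$ is nonamenable, there are
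$C$ and $\lambda<1$ with $\PP(Y_t=y)\leq C\lambda^t$ for all $y$ and $t$ (see
\cite[Section 10]{Woess}). Let $\varphi:Y\to\mathcal T$ be a quasi-isometry
onto the product followed by the projection. The steps of $\varphi(Y_t)$ are
bounded by a constant $\ell$.

Fix a ray in $\mathcal T$. The number of $y$ with $d(y_0,y)\leq t$ such that
$\varphi(y)$ is within distance $\ell$ of the ray grows subexponentially in
$t$. By the Borel--Cantelli lemma, $\varphi(Y_t)$ is almost surely within
distance $\ell$ of the ray only finitely often. Countably many rays cover
$\mathcal T$, so $\varphi(Y_t)$ leaves every finite set. Having bounded steps,
it converges to an end. A sequence with steps at most $\ell$ which converges to
the end of a given ray comes within distance $\ell$ of that ray infinitely
often. Hence the law of the limit has no atoms.

Choose a Borel set of ends of probability strictly between $0$ and $1$. The
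probability that the limit lies in this set is a bounded harmonic function of
the starting point. It is not constant, by L\'evy's zero-one law.
\end{proof}

Let $\Ga$ be as in Corollary~\ref{CorRank}. The Bruhat--Tits building of
$\mathbf G$ over $\mathbf k$ is thick, locally finite, strongly transitive and
of dimension $r$, and $\mathbf G(\mathbf k)$ acts on it properly and
cocompactly (see \cite{Tits}). So $\Ga$ is finitely generated and
quasi-isometric to this building. If $r\geq2$, we apply Theorem~\ref{Theo1}. If
$r=1$, the building is a tree, and we apply Proposition~\ref{PropTree} with
$X'$ a single vertex. \qed

\end{document}
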